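\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\li}{li}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\sigma_{\rm ess}}

\begin{document}

\title[Square root cancellation for Selberg zeta functions]{Square root cancellation for Selberg zeta functions of typical hyperbolic surfaces with few short loops}
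\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eps>0$. We consider convex cocompact hyperbolic surfaces with sufficiently few short loops, for example those whose systole exceeds a constant depending only on $\eps$. For almost every such surface of infinite area we prove the conjecture of Jakobson and Naud up to $\eps$: the Selberg zeta function has finitely many zeros in $\Rea s>\delta/2+\eps$ and infinitely many in $\Rea s>\delta/2-\eps$. The upper bound extends, with the natural shift, to all finite-dimensional twists. For almost every such closed surface we prove the prime geodesic theorem with error $O(x^{1/2+\eps})$ in place of the classical $O(x^{3/4})$. This applies to a Weil--Petersson random surface with probability tending to $1$ as the genus grows.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a convex cocompact Fuchsian group, always assumed to be non-elementary and torsion-free. Thus $\Gamma$ is either cocompact or a Schottky group. Let $\delta\in(0,1]$ be the Hausdorff dimension of its limit set. For a representation $\chi\colon\Gamma\to\GL_n(\C)$, the twisted Selberg zeta function is
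\begin{equation}\label{eq:zeta}
 Z_{\Gamma,\chi}(s)=\prod_{[\gamma]\in[\Gamma]_{\rm p}}\prod_{k=0}^\infty\det\left(1-\chi(\gamma)e^{-(s+k)\ell(\gamma)}\right),
\end{equation}
where $[\Gamma]_{\rm p}$ is the set of primitive hyperbolic conjugacy classes and $\ell(\gamma)$ is the length of the associated periodic geodesic. With a base point $o$ in the hyperbolic plane $\h$, put
\[
 c(\chi)\coloneqq\limsup_{g\in\Gamma,\ g\to\infty}\frac{\log\|\chi(g)\|}{d_\h(o,go)}.
\]
This number vanishes for unitary $\chi$, and \eqref{eq:zeta} converges for $\Rea s>\delta+c(\chi)$.

Fedosova and Pohl \cite{FP} established convergence of such products for non-unitary twists, also in the presence of cusps, and continued them by means of transfer operators. They singled out the understanding of the zeros as the next problem. For unitary twists the zeros have a spectral and topological interpretation, see \cite{Selberg,PP,Borthwick} and the recent work of Doll and Pohl \cite{DP}. The present article is concerned with the \emph{location} of the zeros and with the distribution of periodic geodesics. Two well-known conjectures in this direction predict square root cancellation in the sums $\sum e^{-it\ell(\gamma)}$.

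The first one is an analogue of the Riemann hypothesis for surfaces of infinite area. Let
\[
 \ess(\Gamma,\chi)\coloneqq\inf\{\sigma\in\R\mid Z_{\Gamma,\chi}\text{ has finitely many zeros with }\Rea s>\sigma\}.
\]
Jakobson and Naud \cite{JN} conjectured that $\ess(\Gamma,\mathbf 1)=\delta/2$ for all Schottky groups. Naud \cite{Naud} proved $\ess<\delta$, and Bourgain and Dyatlov showed that the gain depends only on $\delta$ \cite{BD1}. They also proved $\ess<1/2$ \cite{BD2}, building on work of Dyatlov and Zahl \cite{DZ}. These are small improvements of the elementary bound $\min(\delta,1/2)$. In the other direction, \cite{JN} gives $\ess\geq\delta/2-\delta^2$ for $\delta\leq1/2$, and $\ess\geq\delta/2-1/4$ for subgroups of arithmetic groups with $\delta>1/2$. The results on random covers in \cite{MN,CMN} reach the line $\Rea s=\delta/2$, but they concern zeros in a fixed compact set and give no information on $\ess$.

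The second conjecture concerns the counting function
\[
 \pi_{\Gamma,\chi}(x)\coloneqq\sum_{[\gamma]\in[\Gamma]_{\rm p},\ \ell(\gamma)\leq\log x}\tr\chi(\gamma).
\]
For cocompact $\Gamma$ the prime geodesic theorem of Selberg and Huber has the error term $O(x^{3/4})$, whereas $O(x^{1/2+\eps})$ is expected and the exponent $1/2$ cannot be lowered \cite{Huber,Hejhal}. For arithmetic groups the exponent $3/4$ was improved by Iwaniec \cite{Iwaniec}, Luo and Sarnak \cite{LS}, Koyama \cite{Koyama}, Soundararajan and Young \cite{SY}, and others. To our knowledge, no exponent below $3/4$ was known for any non-arithmetic closed surface.

We prove both conjectures for almost every surface, up to an error that is small when the surface has few short loops. The error is measured by
\[
 \kappa(\Gamma)\coloneqq\inf_{R\geq2}\frac{\log\big(R\,n_\Gamma(R)\big)}{R},\qquad n_\Gamma(R)\coloneqq\sup_{z\in\h}\#\{\gamma\in\Gamma\mid d_\h(z,\gamma z)\leq R\}.
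\]
If the systole exceeds $R\geq 2$, then $\kappa(\Gamma)\leq(\log R)/R$. Throughout, `almost every' refers to the Lebesgue measure class on the Teichm\"uller space of any given topological type. In the next two theorems,
\[
 \eps(\Gamma)\coloneqq C_0\,\kappa(\Gamma)
\]
with a sufficiently large \emph{absolute} constant $C_0$.

\begin{mainthm}\label{thmA}
For almost every Schottky group $\Gamma$ with $\eps(\Gamma)<1$ we have
\[
 \left|\ess(\Gamma,\mathbf 1)-\frac\delta2\right|\leq\eps(\Gamma),
\]
and every finite-dimensional representation $\chi$ of $\Gamma$ satisfies
\[
 \ess(\Gamma,\chi)\leq\frac\delta2+c(\chi)+\eps(\Gamma).
\]
\end{mainthm}

Every Schottky group has subgroups of finite index with arbitrarily large systole, and these have the same $\delta$. Hence there are open sets of surfaces on which $\delta$ is close to any prescribed number in $(0,1)$ and $\eps(\Gamma)$ is as small as we like.

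\begin{mainthm}\label{thmB}
For almost every convex cocompact group $\Gamma$ with $\eps(\Gamma)<1$, and for all finite-dimensional unitary representations $\chi$ of $\Gamma$,
\[
 \pi_{\Gamma,\chi}(x)=\sum_{j}\int_2^x\frac{y^{s_j-1}}{\log y}\,dy+O_{\Gamma,\chi}\big(x^{\delta/2+\eps(\Gamma)}\big).
\]
Here $s_j$ runs, with multiplicities, through the finitely many zeros of $Z_{\Gamma,\chi}$ with $\Rea s_j>\delta/2+\eps(\Gamma)$.
\end{mainthm}

\begin{maincor}\label{corC}
There is an absolute constant $C$ such that, with probability tending to $1$ as $g\to\infty$, a Weil--Petersson random closed surface $\Gamma\backslash\h$ of genus $g$ satisfies
\[
 \pi_{\Gamma,\mathbf 1}(x)=\li(x)+O_\Gamma\Big(x^{\frac12+C\frac{\log\log g}{\log g}}\Big)\qquad(x\to\infty).
\]
\end{maincor}

These results do not settle the two conjectures in full. The number $\eps(\Gamma)$ is positive, the exceptional null set is not identified, and surfaces with cusps are not treated.

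The basic idea is to average $|\sum e^{-it\ell(\gamma)}|^2$ over a small piece of Teichm\"uller space. Only those pairs of geodesics survive whose length functions have almost the same gradient. The difficulty is that the number of parameters is fixed, while the number of geodesics grows exponentially. We resolve it by an estimate which holds for \emph{every} surface. A weak version reads as follows.

\begin{mainthm}[see Theorem~\ref{thm:energy}]\label{thmD}
There are absolute constants $C,\kappa_0>0$ with the following property. If $\kappa(\Gamma)<\kappa\leq\kappa_0$, then the number of pairs of periodic geodesics $\gamma,\gamma'$ of length at most $L$ with
\[
 |\nabla\ell(\gamma)-\nabla\ell(\gamma')|<\tfrac12e^{-\kappa L}
\]
is $O_{\Gamma,\kappa}(e^{(\delta+C\kappa)L})$. The gradients are taken in any fixed chart of Teichm\"uller space.
\end{mainthm}

Up to the factor $e^{C\kappa L}$, this is the number of pairs with $\gamma=\gamma'$. The geometric input is provided in Section~\ref{sec:relations}. There we show that an approximate linear relation between the velocities of $k$ limit points under deformation leaves only about $k/2$ of the points free. In Section~\ref{sec:energy} we cut geodesics into blocks, express the Fourier transform of the distribution of gradients as a product of matrices, and use the result of Section~\ref{sec:relations} to bound these matrices as if their entries were independent. Section~\ref{sec:mean} turns this into mean value estimates. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:zeros} and~\ref{sec:pgt}.

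Several ideas have precedents. Block decompositions and non-linear phases on the limit set are central to \cite{Naud,DZ,BD1}, and second moments of transfer operators to \cite{MN}. The construction of deformations by Poincar\'e series is classical in Eichler cohomology \cite{Kra}. Section~\ref{sec:matrices} combines the moment method of random matrix theory with a form of the broad--narrow dichotomy of Bourgain and Guth \cite{BG}. The positivity argument in Section~\ref{sec:lower} starts from that of \cite{JN}.

\section{Preliminaries}

\subsection{Hyperbolic geometry}
We use the disc model of $\h$, with $o=0$ and boundary $\T$. Let $G$ be the group of orientation-preserving isometries, and put $|g|\coloneqq d_\h(o,go)$. Let $\hat g,\check g\in\T$ be the radial projections of $go$ and $g^{-1}o$, chosen arbitrarily if $go=o$. For $x,y\in\T$ we have
\begin{equation}\label{eq:poisson}
 |g'(x)|\asymp\frac{e^{-|g|}}{(e^{-|g|}+|x-\check g|)^2},\qquad |gx-gy|^2=|g'(x)|\,|g'(y)|\,|x-y|^2,
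\end{equation}
with absolute constants. By means of the angle coordinate we identify vector fields on $\T$ with real functions, so that $g^*v=(v\circ g)/|g'|$. The Lie algebra $\fg$ of $G$ is the span of $1,\cos,\sin$.

\subsection{Convex cocompact groups}\label{sec:groups}
Let $\Lambda$ be the limit set of $\Gamma$. Rays from $o$ to $\Lambda$ stay within bounded distance of $\Gamma o$. Conversely, for each $h\in\Gamma$ we can fix $h^+\in\Lambda$ such that $ho$ is within bounded distance of the ray $[o,h^+)$. Put $h^-\coloneqq(h^{-1})^+$. We need the following consequences of Patterson--Sullivan theory \cite{Sullivan1,Borthwick}. For any arc $I$ and $0<\vartheta\leq1$, the set $I\cap\Lambda$ is covered by $O(\vartheta^{-\delta})$ arcs of length $\vartheta|I|$. Further,
\begin{equation}\label{eq:shadow}
 \#\big\{h\in\Gamma\ \big|\ \big||h|-m\big|\leq D,\ h^+\in I\big\}\ll_D(1+e^m|I|)^\delta.
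\end{equation}
For large $L$, the number of periodic geodesics with length in $[L,L+1]$ is $\asymp e^{\delta L}/L$.

We call $(g,x)\in\Gamma\times\Lambda$ \emph{$D$-aligned} if $go$ is within distance $D$ of the ray $[o,gx)$. In this case $-\log|g'(x)|=|g|+O(D)$. A \emph{$D$-family of level $L$} is a set of $D$-aligned pairs $(g,x)$ with $|g|\leq L$ and pairwise distinct first entries. We represent each non-trivial conjugacy class by a pair $(\gamma,x)$, where the axis of $\gamma$ passes within bounded distance of $o$ and $x$ is the attracting fixed point of $\gamma$. These pairs are $D$-aligned for some $D=D(\Gamma)$.

\subsection{Deformations}\label{sec:def}
The injective homomorphisms $\Gamma\to G$ with convex cocompact image form a real analytic manifold. Its tangent space at the inclusion is the space of cocycles $Z^1(\Gamma,\fg)$ \cite{Weil}. Its components fibre over Teichm\"uller spaces, so it suffices to prove our statements almost everywhere on this manifold.

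Fix an analytic chart $u\mapsto(g\mapsto g_u)$, $u\in\R^d$, centered at the inclusion. It extends to a holomorphic family of representations in $\PSL_2(\C)$ on a complex ball. On a smaller ball, the limit set moves holomorphically \cite{Sullivan2}. This means that there is a continuous map $(u,x)\mapsto x_u$, holomorphic in $u$ and injective in $x\in\Lambda$, with $x_0=x$ and $(gx)_u=g_ux_u$. We may assume $1/2<|x_u|<3/2$. Put
\[
 \tau_{g,x}(u)\coloneqq-\log\frac{x_u\,g_u'(x_u)}{g_u(x_u)}.
\]
For real $u$ this is $-\log|g_u'(x_u)|$, and it equals $\ell(g_u)$ if $x$ is the attracting fixed point of $g$. The relation $\tau_{gh,x}=\tau_{g,hx}+\tau_{h,x}$, applied to a shortest word for $g$, shows that $\tau_{g,x}$ is holomorphic on a fixed complex ball and satisfies there
\begin{equation}\label{eq:taubound}
 |\tau_{g,x}(u)|\ll|g|.
\end{equation}
Taking gradients with respect to real $u$ at $u=0$, we define vectors in $\R^d$ by
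\[
 b_{g,x}\coloneqq\nabla\tau_{g,x},\qquad V(x)\coloneqq\nabla\arg x_u,\qquad\Phi(x,y)\coloneqq2\nabla\log|x_u-y_u|.
\]
Direct differentiation and \eqref{eq:poisson} give
\begin{align}
 \Phi(x,y)&=\cot\Big(\frac{\arg x-\arg y}2\Big)\big(V(x)-V(y)\big),\label{eq:Phi}\\
 b_{g,x}+b_{g,y}&=\Phi(x,y)-\Phi(gx,gy).\label{eq:cocycle}
\end{align}

\begin{lemma}\label{lem:V}
\begin{enumerate}[{\rm (i)}]
\item For $x,y\in\Lambda$ we have $|V(x)-V(y)|\ll|x-y|\log(4/|x-y|)$.
\item Let $v$ be a continuous vector field on $\T$ with $\gamma^*v-v\in\fg$ for all $\gamma\in\Gamma$. Then $v|_\Lambda=\xi\cdot V$ for some $\xi\in\R^d$ with $|\xi|\ll\|v\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log(4/|x_u-y_u|)$ is positive and pluriharmonic. Harnack's inequality gives $|\Phi(x,y)|\ll\log(4/|x-y|)$. Since $V$ is bounded, (i) follows from \eqref{eq:Phi}.

Differentiating $(gx)_u=g_ux_u$ shows that $g\mapsto g^*(\xi\cdot V)-\xi\cdot V$ is the cocycle of the tangent vector $\xi$. Choose $\xi$ such that this cocycle is $g\mapsto g^*v-v$. Evaluation on generators gives $|\xi|\ll\|v\|_\infty$. The vector field $v-\xi\cdot V$ on $\Lambda$ is $\Gamma$-invariant. It therefore vanishes at all hyperbolic fixed points, and these are dense in $\Lambda$.
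\end{proof}

\subsection{Selberg zeta function}\label{sec:zeta}
In the half-plane of convergence we have
\begin{equation}\label{eq:logder}
 \frac{Z'_{\Gamma,\chi}}{Z_{\Gamma,\chi}}(s)=\sum_{[\gamma]\neq[1]}\lambda(\gamma)\tr\chi(\gamma)e^{-s\ell(\gamma)},\qquad\lambda(\gamma)\coloneqq\frac1{m(\gamma)}\,\frac{\ell(\gamma)}{1-e^{-\ell(\gamma)}},
\end{equation}
where $\gamma$ is the $m(\gamma)$-th power of a primitive element. For unitary $\chi$, the function $Z=Z_{\Gamma,\chi}$ is entire of order at most $2$ \cite{Hejhal,Borthwick,PS}. If it has finitely many zeros in $\Rea s>\sigma$, then the Borel--Carath\'eodory theorem yields, for each $\sigma'>\sigma$,
\begin{equation}\label{eq:BC}
 (Z'/Z)(s)\ll|\Ima s|^3\qquad(\Rea s\geq\sigma',\ |\Ima s|\text{ large}).
\end{equation}
For cocompact $\Gamma$ and unitary $\chi$, there are finitely many zeros in $\Rea s>1/2$ \cite{Selberg,Hejhal}.

Now let $\Gamma$ be a Schottky group, and let $a$ run through the Schottky generators and their inverses. Then $\Lambda$ is a disjoint union of compact pieces $\Lambda_a=a(\Lambda\smallsetminus\Lambda_{a^{-1}})$, and this structure persists under small deformations. For every $\chi$, the function $Z_{\Gamma,\chi}$ is entire and is the Fredholm determinant of a transfer operator on holomorphic functions \cite[Theorem~4.2]{FP}. Restricting an eigenfunction to $\Lambda$, we obtain for each zero $s$ a Lipschitz function $f\colon\Lambda\to\C^n$, $f\neq0$, with
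\begin{equation}\label{eq:eigen}
 f(x)=\sum_{a\colon x\notin\Lambda_{a^{-1}}}|a'(x)|^s\chi(a)^{-1}f(ax).
\end{equation}

\subsection{Further notations}
The letter $C$ denotes absolute constants, which may change from line to line, and $\kappa_0>0$ is a sufficiently small absolute constant. Unless stated otherwise, the constants implied in $\ll$, $\asymp$ and $O$ may depend on $\Gamma$, the chart, $\kappa$, $D$ and other fixed data. On $\R^d$ we use the maximum norm.

For a finite family $(b_i)$ in $\R^d$ and $r>0$, let $\mc E(r)$ be the number of quadruples of indices with $|b_{i_1}-b_{i_2}-b_{i_3}+b_{i_4}|<r$. Let $\Ex_r$ denote the expectation with respect to the Fej\'er distribution of $\xi\in\R^d$, given by
\[
 \Ex_r\,e^{i\xi\cdot y}=\prod_{j=1}^d\max(1-|y_j|/r,0).
\]
Then
\begin{equation}\label{eq:fejer}
 2^{-d}\mc E(r/2)\leq\Ex_r\Big|\sum_ie^{i\xi\cdot b_i}\Big|^4\leq\mc E(r).
\end{equation}

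\section{Linear relations between velocities of limit points}\label{sec:relations}

In this section and the next we fix $\kappa$ with $\kappa(\Gamma)<\kappa\leq\kappa_0$. We choose $R\geq2$ with $R\,n_\Gamma(R)\leq e^{\kappa R}$ and set
\[
 H\coloneqq e^{\kappa R},\qquad q\coloneqq\lfloor e^{R/8}\rfloor.
\]
Since $\kappa_0$ is small, we have $H\geq R\geq1/\kappa$ and $q\geq H^{100}$. A ball of radius $R/2$ contains at most $H$ points of any $\Gamma$-orbit. Considering the powers of an element shows that the systole is at least $1/H$.

\begin{prop}\label{prop:relations}
Let $k\leq H^2$, $A\geq1$ and $0<\vartheta\leq1$. Let $I_1,\ldots,I_k$ be arcs of length at most $1$, and let $W\subseteq\R^d$ be a subspace of dimension at most $4$. Let $\mc S$ be the set of $(x_j)\in\prod_j(I_j\cap\Lambda)$ for which there are real numbers $a_j$ with
\[
 A^{-1}\leq|a_j|\,|I_j|\leq A,\qquad\dist\Big(\sum_{j=1}^ka_jV(x_j),W\Big)\leq\vartheta.
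\]
Then $\mc S$ is covered by $O_{\Gamma,\kappa,A}(\vartheta^{-k(\delta/2+C\kappa)})$ boxes with side lengths $\vartheta|I_j|$.
\end{prop}

The trivial bound is $\vartheta^{-k\delta}$. To halve the exponent we first construct deformations that move a given part of $\Lambda$ in a prescribed way. We then use them to read the relation at one scale, and finally iterate over the scales.

\subsection{Localized deformations}
In this subsection and the next, the implied constants are absolute.

\begin{lemma}\label{lem:poincare}
Let $h\in G$, and let $w$ be a $C^3$ vector field on $\T$. There is a continuous vector field $v$ on $\T$ such that $\gamma^*v-v\in\fg$ for all $\gamma\in\Gamma$, $\|v\|_\infty\ll H\|w\|_{C^3}$, and for every $\tilde h\in G$,
\[
 \inf_{p\in\fg}\Big\|\tilde h^*v-p-\sum_{g\in h^{-1}\Gamma\tilde h,\ |g|\leq R/2}g^*w\Big\|_\infty\ll H^2q^{-4}\|w\|_{C^3}.
\]
\end{lemma}

\begin{proof}
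Suppose that $\|w\|_{C^3}=1$. For $g\in G$ let $p_g\in\fg$ have the same $2$-jet at $\hat g$ as $w$. Let $x\in\T$ and $r\coloneqq e^{-|g|}+|x-\check g|$. Applying \eqref{eq:poisson} to $g$ at $x$ and to $g^{-1}$ at $gx$, we get $|gx-\hat g|\ll e^{-|g|}/r$. Hence
\[
 |g^*(w-p_g)(x)|\ll\frac{|gx-\hat g|^3}{|g'(x)|}\ll\frac{e^{-2|g|}}{e^{-|g|}+|x-\check g|}.
\]
For $g\in h^{-1}\Gamma\tilde h$, the points $g^{-1}o$ form an isometric copy of a $\Gamma$-orbit. Thus $O(H)$ of these $g$ satisfy $n\leq|g|<n+1$ and have $\check g$ in a given arc of length $e^{-n}$. It follows that, uniformly in $x$,
\begin{equation}\label{eq:shell}
 \sum_{g\in h^{-1}\Gamma\tilde h,\ n\leq|g|<n+1}|g^*(w-p_g)(x)|\ll H(n+1)e^{-n}.
\end{equation}
Therefore $\sum_{\gamma\in\Gamma}(h^{-1}\gamma)^*w$ converges unconditionally in the Banach space $C(\T)/\fg$, on which each element of $G$ acts by a bounded operator. The sum is $\Gamma$-invariant and has a representative $v$ of norm $O(H)$. Its pullback by $\tilde h$ is the sum of $g^*w$ over $g\in h^{-1}\Gamma\tilde h$. By \eqref{eq:shell}, the terms with $|g|>R/2$ contribute $O(HRe^{-R/2})$.
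\end{proof}

\subsection{Relations at a single scale}
The \emph{children} of an arc are the $q$ half-open arcs of equal length into which it divides.

\begin{lemma}\label{lem:onescale}
There is $c_\Gamma>0$ with the following property. Let $k$, $I_j$ and $W$ be as in Proposition~\ref{prop:relations}. Let $\mc S_0$ be the set of $(x_j)\in\prod_j(I_j\cap\Lambda)$ for which there are real $a_j$ with
\[
 1\leq|a_j|\,|I_j|\leq2,\qquad\dist\Big(\sum_ja_jV(x_j),W\Big)\leq c_\Gamma q^{-4}.
\]
Then, for all non-negative functions $\mu_j$ on the children of $I_j$,
\begin{equation}\label{eq:BL}
 \sum_{(J_1,\ldots,J_k)}\ \prod_j\mu_j(J_j)^{1/2}\leq H^{Ck}\prod_j\Big(\sum_J\mu_j(J)\Big)^{1/2},
\end{equation}
where the left sum is over the tuples of children whose product meets $\mc S_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: The combinatorial claim.} We will construct sets $\mc C_i$ and $\mc C_{ij}(J)$, for $j\neq i$ and $J$ a child of $I_j$, each consisting of at most $H^C$ children of $I_i$, such that every tuple in \eqref{eq:BL} satisfies
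\begin{equation}\label{eq:pairing}
 J_i\in\mc C_i\cup\bigcup_{j\neq i}\mc C_{ij}(J_j)\qquad(i=1,\ldots,k).
\end{equation}
By symmetry it suffices to consider $i=1$.

Choose $h_j\in G$ mapping a fixed half-circle onto $I_j$, with $|h_j'|\asymp|I_j|$ on this half-circle. For $\mathbf x\in\mc S_0$ put $y_j\coloneqq h_j^{-1}x_j$ and $\alpha_j\coloneqq a_j|h_j'(y_j)|$. Then $|\alpha_j|\asymp1$, and every vector field $v$ satisfies
\begin{equation}\label{eq:rescale}
 \sum_ja_jv(x_j)=\sum_j\alpha_j\,(h_j^*v)(y_j).
\end{equation}
The set $\mc G_j\coloneqq\{g\in h_1^{-1}\Gamma h_j\mid|g|\leq R/2\}$ has at most $H$ elements. Call a pair $(j,g)$ with $g\in\mc G_j$ \emph{active} for $\mathbf x$ if $|g'(y_j)|\leq H^4$. Let $Y(\mathbf x)$ be the set of the points $gy_j$ for the active pairs; it has at most $H^3$ elements. Call $\mathbf x$ \emph{isolated} if $(1,\mathrm{id})$ is the only active pair with $|gy_j-y_1|\leq1/q$.

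\emph{Step 2: Tuples that are not isolated.} Let $(j,g)\neq(1,\mathrm{id})$ be active with $|gy_j-y_1|\leq1/q$. Suppose first that $j\neq1$. The set of $y\in h_j^{-1}J_j$ with $|g'(y)|\leq H^4$ consists of at most two arcs, and its image under $g$ has length $O(H^4/q)$. Given $J_j$, and letting $g$ range over $\mc G_j$, this leaves $O(H^5)$ possibilities for $J_1$. They form $\mc C_{1j}(J_j)$.

Suppose now that $j=1$. Then $g$ is hyperbolic with translation length $\ell\geq1/H$. Its attracting and repelling fixed points $z_\pm$ satisfy the cross-ratio identity
\[
 |gy-y|\,|z_+-z_-|=(1-e^{-\ell})\,|y-z_+|\,|gy-z_-|.
\]
This implies $|gy-y|\gg H^{-1}\min_\pm|y-z_\pm|$, as one sees by distinguishing whether or not $|gy-y|\leq|y-z_-|/2$. Hence $y_1$ is within $O(H/q)$ of a fixed point of $g$. We put the resulting $O(H^2)$ children into $\mc C_1$.

\emph{Step 3: Isolated tuples.} Let $\mathbf x^\nu$ be isolated tuples such that the points $y_1^\nu$ have pairwise distance greater than $2/q$. We show that their number is less than $(2H^3+1)(3k+5)$. The first coordinates of all isolated tuples then lie in $H^C$ children, which we add to $\mc C_1$, and \eqref{eq:pairing} follows.

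Assume the contrary. Join $\nu$ and $\nu'\neq\nu$ by an edge if $Y(\mathbf x^\nu)$ contains a point within $1/q$ of $y_1^{\nu'}$, or vice versa. This graph has average degree at most $2H^3$. By Tur\'an's theorem it has $3k+5$ pairwise non-adjacent vertices, and we discard all others.

Let $w_\nu$ be a function supported within distance $1/q$ of $y_1^\nu$, with $0\leq w_\nu\leq1$, $w_\nu(y_1^\nu)=1$ and $\|w_\nu\|_{C^3}\ll q^3$. Lemma~\ref{lem:poincare} with $h=h_1$ provides vector fields $v_\nu$ and elements $p_{j\nu}\in\fg$ with
\[
 h_j^*v_\nu=p_{j\nu}+\sum_{g\in\mc G_j}g^*w_\nu+O(H^2/q).
\]
By Lemma~\ref{lem:V} we have $v_\nu|_\Lambda=\xi_\nu\cdot V$ with $|\xi_\nu|\ll_\Gamma Hq^3$. The conditions
\[
 \sum_\nu c_\nu p_{j\nu}=0\quad(j=1,\ldots,k),\qquad\sum_\nu c_\nu\xi_\nu\perp W
\]
are at most $3k+4$ homogeneous linear equations. They have a real solution with $\max|c_\nu|=c_{\nu_0}=1$. Put $v\coloneqq\sum c_\nu v_\nu$ and $w\coloneqq\sum c_\nu w_\nu$, so that $|w|\leq1$.

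We evaluate \eqref{eq:rescale} for this $v$ and the tuple $\mathbf x^{\nu_0}$. If $c_\Gamma$ is small enough, then the left hand side is $O(H^3/q)$. The right hand side is
\[
 \sum_j\sum_{g\in\mc G_j}\alpha_j\frac{w(gy_j)}{|g'(y_j)|}+O(H^6/q).
\]
The pair $(1,\mathrm{id})$ contributes $\alpha_1$. The other active pairs contribute nothing, because $\mathbf x^{\nu_0}$ is isolated and $\nu_0$ is not adjacent to any remaining vertex. The inactive pairs contribute $O(H^3\cdot H^{-4})$. Thus $|\alpha_1|\ll1/H$, which is a contradiction for small $\kappa_0$.

\emph{Step 4: Proof of \eqref{eq:BL}.} We may assume that $\sum_J\mu_j(J)=1$ for all $j$. To each tuple we assign a map $\phi\colon\{1,\ldots,k\}\to\{0,\ldots,k\}$ that records \eqref{eq:pairing}: either $\phi(i)=0$ and $J_i\in\mc C_i$, or $\phi(i)=j\neq i$ and $J_i\in\mc C_{ij}(J_j)$. In each cycle of $\phi$ we select an index $j$ for which $\mu_j(J_j)$ is largest. Let $F$ be the set of selected indices. All cycles have length at least $2$, and so
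\[
 \prod_j\mu_j(J_j)^{1/2}\leq\prod_{j\in F}\mu_j(J_j).
\]
Every orbit of $\phi$ reaches $F\cup\{0\}$. Hence $\phi$, $F$ and $(J_j)_{j\in F}$ determine the tuple up to $H^{Ck}$ possibilities. The left hand side of \eqref{eq:BL} is therefore at most $(k+1)^k2^kH^{Ck}$. Since $k\leq H^2$, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:relations}}
Multiply the relation by $A$, split $\mc S$ according to the dyadic sizes of the numbers $|a_j||I_j|$, and cut each $I_j$ into a corresponding number of equal arcs. At the cost of a bounded factor, we may then assume that $1\leq|a_j||I_j|\leq2$ and that the distance to $W$ is at most $A\vartheta$.

Let $n\geq0$ be maximal with $A\vartheta q^n\leq c_\Gamma q^{-4}$; if there is no such $n$, then the claim is trivial. For $0\leq i<n$, multiplying the relation by $q^i$ shows that Lemma~\ref{lem:onescale} applies to the part of $\mc S$ in any product of descendants of generation $i$. Let $\mu_j(J)$ be the number of descendants of $I_j$ of generation $n$ which lie in $J$ and meet $\Lambda$. Applying \eqref{eq:BL} successively for $i=n-1,\ldots,0$, we find that $\mc S$ meets at most
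\[
 H^{Ckn}\prod_j\mu_j(I_j)^{1/2}\ll H^{Ckn}q^{nk\delta/2}
\]
boxes of generation $n$. Since $q^n\asymp1/\vartheta$ and $H\leq q^{9\kappa}$, the proposition follows. \qed

\section{Separation of length gradients}\label{sec:energy}

For a $D$-family $\mc A$ we write $\mc E(\mc A,r)$ for the quantity $\mc E(r)$ formed with the vectors $b_{g,x}$, $(g,x)\in\mc A$.

\begin{thm}\label{thm:energy}
Let $\kappa(\Gamma)<\kappa\leq\kappa_0$. Every $D$-family $\mc A$ of level $L$ satisfies
\[
 \mc E(\mc A,e^{-\kappa L})\ll_{\Gamma,\kappa,D}e^{(2\delta+C\kappa)L}.
\]
\end{thm}

The number of pairs at distance less than $r/2$ is at most $\mc E(r)^{1/2}$, so this contains Theorem~\ref{thmD}. Throughout this section let
\[
 K\coloneqq\lceil1/\kappa\rceil.
\]

\subsection{Norms of oscillatory matrices}\label{sec:matrices}
The coefficients in Proposition~\ref{prop:relations} must not be small. In the moment method, this means that we have to avoid walks which nearly backtrack. The next lemma serves this purpose.

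\begin{lemma}\label{lem:broad}
Let $M$ be a matrix whose rows and columns are labelled by points of arcs $I$ and $J$, respectively, with repetitions allowed. Cut each of the two arcs into $Q$ equal pieces. Suppose that the rows belonging to any one piece, and likewise the columns belonging to any one piece, form a matrix of norm at most $10^{-4K}\|M\|$. Then there are unions $I^1,I^2$ of pieces of $I$, at angular distance at least $|I|/Q$, and unions $J^1,J^2$ of pieces of $J$, at angular distance at least $|J|/Q$, such that the associated coordinate projections $P_1,P_2$ and $P_1',P_2'$ satisfy
\[
 \|\Pi\|\geq\tfrac12\big(\|M\|/9\big)^{4K},\qquad\Pi\coloneqq(MP_2'M^*P_2MP_1'M^*P_1)^K.
\]
\end{lemma}

\begin{proof}
Assume that $\|M\|=1$, and take unit vectors $f,f'$ with $Mf'=f$ and $M^*f=f'$. Let $\omega_0,\ldots,\omega_Q$ be independent and uniformly distributed in $\{0,1,2\}$. For $e\in\{1,2\}$, put the $i$-th piece of $I$ into $I^e$ if $\omega_{i-1}=0$ and $\omega_i=e$. This has probability $1/9$. Adjacent pieces are never both selected, and non-adjacent pieces are treated independently. If $f_i$ is the part of $f$ in the $i$-th piece, then the expectation of $\|M^*(9P_e-1)f\|^2$ is at most
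\[
 C\sum_i\|M^*f_i\|^2\leq C\,10^{-8K}.
\]
We proceed in the same way for $J$. For some outcome we thus have
\[
 \|9M^*P_ef-f'\|+\|9MP_e'f'-f\|\leq C\,10^{-4K}\qquad(e=1,2).
\]
The operators occurring here have norm at most $9$. Hence $\|9^{4K}\Pi f-f\|\leq C(9/10)^{4K}\leq1/2$.
\end{proof}

Let $m\geq1$, let $D'$ be fixed, and put
\[
 \mc B\coloneqq\big\{h\in\Gamma\ \big|\ \big||h|-m\big|\leq D'\big\},\qquad\rho\coloneqq m^2e^{-m}.
\]

\begin{prop}\label{prop:matrix}
Let $I_0,J_0$ be fixed arcs of length at most $1$ with disjoint closures. For $\xi\in\R^d$ let $M_\xi$ be the matrix with entries $e^{i\xi\cdot\Phi(h^-,\tilde h^+)}$, where $h,\tilde h\in\mc B$, $h^-\in I_0$ and $\tilde h^+\in J_0$. Then
\[
 \Ex_\rho\|M_\xi\|^{8K}\ll e^{(4K\delta+C)m}.
\]
\end{prop}

\begin{proof}
We label the row $h$ by $h^-$ and the column $\tilde h$ by $\tilde h^+$. Let $\beta\coloneqq10^{4K}$, $Q\coloneqq\beta^{16K}$ and $n_*\coloneqq\lceil m/\log Q\rceil$. Among all $Q$-adic subarcs $I\subseteq I_0$ and $J\subseteq J_0$ of generations $n,n'\leq n_*$, choose a pair that maximizes $\beta^{n+n'}\|M_{IJ}\|$. Here $M_{IJ}$ is the corresponding submatrix of $M_\xi$. Then
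\[
 \|M_\xi\|^{8K}\leq Q^{n_*}\|M_{IJ}\|^{8K}\ll e^m\|M_{IJ}\|^{8K}.
\]
If $n=n_*$ or $n'=n_*$, then $M_{IJ}$ has $O(e^{\delta m})$ entries by \eqref{eq:shadow}, and so $\|M_{IJ}\|^{8K}\ll e^{4K\delta m}$. Otherwise Lemma~\ref{lem:broad} applies by maximality, and gives $\|M_{IJ}\|^{8K}\ll\tr\Pi\Pi^*$. There are $O(e^{2m})$ choices of $I,J,I^e,J^e$. It therefore suffices to prove $\Ex_\rho\tr\Pi\Pi^*\ll e^{(4K\delta+C)m}$ for each fixed choice. Note that $|I|,|J|\gg e^{-m}$.

The trace is a sum over closed walks of length $8K$. Their labels $x_j$, $j$ modulo $8K$, lie in $I$ for even $j$ and in $J$ for odd $j$. By \eqref{eq:Phi}, a walk contributes $e^{i\xi\cdot y}$ with
\[
 y=\sum_j(-1)^j\Phi(x_j,x_{j+1})=\sum_ja_jV(x_j),
\]
where
\[
 a_j=(-1)^j\Big(\cot\frac{\arg x_j-\arg x_{j+1}}2-\cot\frac{\arg x_j-\arg x_{j-1}}2\Big).
\]
In particular $|a_j|\asymp|x_{j+1}-x_{j-1}|$. The expectation of the trace is at most the number of walks with $|y|<\rho$.

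Unless $j\in\{0,1,-1,4K\}$, the projections in $\Pi$ force one of $x_{j-1},x_{j+1}$ into $I^1$ and the other into $I^2$, or one into $J^1$ and the other into $J^2$. For these $k\coloneqq8K-4$ indices, half of which are even, we get $|a_j|\asymp|J|$ for even $j$ and $|a_j|\asymp|I|$ for odd $j$.

Put $\vartheta\coloneqq\rho/(|I||J|)$. If $\vartheta>1$, then by \eqref{eq:shadow} the total number of walks is
\[
 \ll(e^{2m}|I||J|)^{4K\delta}\leq(m^2e^m)^{4K\delta}.
\]
If $\vartheta\leq1$, then we fix the four exceptional vertices, in $O(e^{4m})$ ways, and let $W$ be the span of their vectors $V(x_j)$. We divide $y$ by $|I||J|$ and apply Proposition~\ref{prop:relations}. By \eqref{eq:shadow}, each of the resulting boxes accounts for $O((\vartheta^2|I||J|e^{2m})^{k\delta/2})$ walks. Thus the number of walks is
\[
 \ll e^{4m}\vartheta^{-Ck\kappa}\big(\vartheta|I||J|e^{2m}\big)^{k\delta/2}=e^{4m}\vartheta^{-Ck\kappa}(m^2e^m)^{k\delta/2}.
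\]
Since $k\kappa\leq16$ and $\vartheta\geq e^{-m}$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}
Split $\mc A$ according to $\lceil|g|\rceil$, and use \eqref{eq:fejer} and the triangle inequality in $L^4$. We see that it suffices to bound $\mc E(\mc A,2e^{-\kappa L})$ when $L$ is large and $L-1<|g|\leq L$ on $\mc A$. Put $m\coloneqq L/K\leq\kappa L$.

Let $(g,x)\in\mc A$. Write $g=g_1\cdots g_K$ in such a way that $g_1\cdots g_jo$ is within bounded distance of the point at distance $jm$ from $o$ on the ray $[o,gx)$. Then $g_j\in\mc B$ for a suitable fixed $D'$. Put $x_{K+1}\coloneqq x$ and $x_j\coloneqq g_jx_{j+1}$. The point $g_jo$ is within bounded distance of $[o,x_j)$. The point $o$ is within bounded distance of $[g_j^{-1}o,x_{j+1})$, and of $[ho,hh^-)$ for every $h\in\mc B$. Therefore
\[
 |x_j-g_j^+|\ll e^{-m},\qquad|x_{j+1}-g_j^-|\gg1,\qquad|h^+-hh^-|\gg1.
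\]
By \eqref{eq:cocycle},
\[
 b_{g,x}=\sum_{j=1}^Kb_{g_j,x_{j+1}}=\sum_{j=1}^K\Big(\Phi(g_j^-,x_{j+1})-\Phi(g_jg_j^-,x_j)-b_{g_j,g_j^-}\Big).
\]
Fix an $e^{-m}$-net of $O(e^m)$ points in $\Lambda$, and let $z$ be a point of the net closest to $x$. With $B(h)\coloneqq-\Phi(hh^-,h^+)-b_{h,h^-}$, Lemma~\ref{lem:V}(i) gives $b_{g,x}=\tilde b+O(me^{-m})$, where
\[
 \tilde b=\tilde b(g_1,\ldots,g_K,z)\coloneqq\sum_{j=1}^KB(g_j)+\sum_{j=1}^{K-1}\Phi(g_j^-,g_{j+1}^+)+\Phi(g_K^-,z).
\]

Fix a finite partition of $\T$ into arcs so short that the two points of each pair $(g_j^-,g_{j+1}^+)$ and $(g_K^-,z)$ lie in arcs with disjoint closures. Let $S(\xi)$ be the sum of $e^{i\xi\cdot\tilde b}$ over \emph{all} tuples $(g_1,\ldots,g_K,z)$ with this property, where $g_j\in\mc B$ and $z$ is in the net. Distinct elements of $\mc A$ give distinct tuples. Since $me^{-m}=o(\rho)$, we obtain from \eqref{eq:fejer} that
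\[
 \mc E(\mc A,2e^{-\kappa L})\ll\Ex_\rho|S(\xi)|^4.
\]
Now $S(\xi)=f_1^{\,t}(\Delta N_\xi)^{K-1}\Delta f_2$. Here $\Delta$ is the unitary diagonal matrix with entries $e^{i\xi\cdot B(h)}$, and $N_\xi$ is a sum of boundedly many matrices as in Proposition~\ref{prop:matrix}, extended by zero. The vector $f_1$ has all entries equal to $1$, and the entries of $f_2$ are $O(e^m)$. Hence $|S(\xi)|\ll e^{2m}\|N_\xi\|^{K-1}$, and
\[
 \Ex_\rho|S|^4\ll e^{8m}\big(1+\Ex_\rho\|N_\xi\|^{8K}\big)^{1/2}\ll e^{(2K\delta+C)m}\leq e^{(2\delta+C\kappa)L}.
\]
This proves Theorem~\ref{thm:energy}. \qed

\section{Mean values over the deformation space}\label{sec:mean}

\subsection{Localization}\label{sec:local}
Fix a rational $\kappa\in(0,\kappa_0]$ and an integer $\sigma_0\geq4$, and put $\eta\coloneqq\kappa/(2\sigma_0)$. Let $\Gamma$ be any convex cocompact group, with a chart as in Section~\ref{sec:def}. From now on $|g|$, $\delta$ and $c(\chi)$ refer to $\Gamma$, and a subscript $u$ refers to the deformed group $\Gamma_u$. We fix $D=D(\Gamma)$ large enough for all families used below.

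By \eqref{eq:taubound} and Harnack's inequality, on a small closed real cube $U$ around $0$ we have
\begin{equation}\label{eq:distortion}
 |\tau_{g,x}(u)-\tau_{g,x}(0)|\leq\eta|g|,\qquad|x_u-y_u|\ll|x-y|^{3/4}.
\end{equation}
Since $|g_u|=\max_{x\in\Lambda}\tau_{g,x}(u)+O(1)$, it follows that $|\delta_u-\delta|\leq\kappa$, and that $|c_u(\chi)-c(\chi)|\leq\kappa$ whenever $c_u(\chi)\leq\sigma_0$.

For $A\in\N$ let $E_A$ be the set of $u\in U$ such that, for all $L\geq1$ and all $D$-families $\mc A$ of level $L$,
\begin{equation}\label{eq:EA}
 \mc E_u(\mc A,2e^{-2\kappa L})\leq Ae^{(2\delta+C_1\kappa)L}.
\end{equation}
Here $\mc E_u$ is formed with the vectors $\nabla\tau_{g,x}(u)$. The set $E_A$ is closed. By the Morse lemma, a $D$-family of level $L$ for $\Gamma$ is a $D_u$-family of level $(1+\eta)L+O(1)$ for $\Gamma_u$. If the absolute constant $C_1$ is large enough, Theorem~\ref{thm:energy} thus shows that every $u\in U$ with $\kappa(\Gamma_u)<\kappa$ lies in some $E_A$.

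For $n,A\in\N$ and rational $c\in[0,\sigma_0-3]$, let $\mc X$ be the compact set of representations $\chi\colon\Gamma\to\GL_n(\C)$ with $\|\chi(g)\|\leq Ae^{c|g|}$ for all $g$.

There are countably many choices of $\kappa,\sigma_0,n,A,c$, and for each of them countably many cubes $U$ cover the deformation space. For a given group and representation, we may take $\kappa$ between $\kappa(\Gamma_u)$ and $2\kappa(\Gamma_u)$, then $\sigma_0$ large, and then $c$ between $c(\chi)$ and $c(\chi)+\kappa$. Consequently:

\medskip
\emph{It suffices to prove Theorems~\ref{thmA} and~\ref{thmB} for almost all $u$ in a fixed set $E=E_A$ and all $\chi$ in a fixed set $\mc X$, with $\delta$, $c$ and $C\kappa$ in place of $\delta_u$, $c_u(\chi)$ and $\eps(\Gamma_u)$. For unitary representations we may take $c=0$.}

\subsection{Averages over small cubes}

\begin{lemma}\label{lem:cube}
Let $T$ be large, $r\coloneqq T^{-2/3}$ and $u_1\in U$. Let $(\Omega,\nu)$ be a finite measure space. For $\omega\in\Omega$ let $\phi_\omega$ be real on real points, and holomorphic and $O(T\log T)$ on a fixed complex neighborhood of $U$. Let $a_\omega$ be holomorphic with $|a_\omega|\leq1$ on the polydisc $|u-u_1|\leq2r$. Then
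\begin{multline*}
 r^{-d}\int_{|u-u_1|\leq r}\Big|\int_\Omega a_\omega(u)e^{i\phi_\omega(u)}\,d\nu(\omega)\Big|^2du\\
 \ll(\nu\times\nu)\big\{(\omega,\omega')\ \big|\ |\nabla\phi_\omega(u_1)-\nabla\phi_{\omega'}(u_1)|\leq T^{2/3}\big\}.
\end{multline*}
\end{lemma}

\begin{proof}
Write $u=u_1+rz$. On the polydisc $|z|\leq2$, the remainder of the linear approximation of $\phi_\omega$ is $O(r^2T\log T)=O(1)$. By Cauchy's estimates,
\[
 a_\omega(u)e^{i\phi_\omega(u)}=\sum_{\alpha\in\N_0^d}c_\alpha(\omega)z^\alpha e^{irz\cdot\nabla\phi_\omega(u_1)},\qquad|c_\alpha(\omega)|\ll2^{-\alpha_1-\cdots-\alpha_d}.
\]
Apply the triangle inequality in $L^2$ to the sum over $\alpha$, and use $|z^\alpha|\leq1$. Then majorize the indicator function of the unit cube by a multiple of $\prod_j(\sin(z_j/2)/z_j)^2$ and expand the square. The Fourier transform of this majorant is bounded and supported in the unit cube, which gives the claim.
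\end{proof}

\begin{prop}\label{prop:mean}
Let $L\geq0$, let $T\geq e^{7\kappa L}$ be large, and let $s=\sigma+it$ with $0\leq\sigma\leq\sigma_0$ and $T/2\leq|t|\leq4T$. Let $\mc A$ be a $D$-family on which $||g|-L|\leq D$, partitioned into sets $\mc A_j$. Let $|\theta_g|\leq1$, and let $F$ be holomorphic with $F(z)\ll1+|z|$ on $|\Ima z|\leq1$. Then, for either choice of sign,
\[
 \int_E\sup_{\chi\in\mc X}\sum_j\Big\|\sum_{(g,x)\in\mc A_j}\theta_g\,\chi(g)^{\pm1}F\big(\tau_{g,x}(u)\big)e^{-s\tau_{g,x}(u)}\Big\|^2du\ll e^{(\delta+2c-2\sigma+C\kappa)L}.
\]
\end{prop}

\begin{proof}
First we omit the factor $\chi(g)^{\pm1}$. Cover $E$ with bounded overlap by cubes of radius $T^{-2/3}$ with centers $u_1\in E$. Apply Lemma~\ref{lem:cube} to each $\mc A_j$, with phases $-t\tau_{g,x}$. By \eqref{eq:taubound} and \eqref{eq:distortion}, the amplitudes are $O(e^{(\kappa-\sigma)L})$ on the polydiscs. After summing over $j$, we have to count pairs in $\mc A$ whose gradients at $u_1$ differ by at most $2T^{-1/3}<e^{-2\kappa(L+D)}$. By \eqref{eq:EA} there are $O(e^{(\delta+C\kappa)L})$ such pairs. This proves the estimate without $\chi$, and with $c=0$.

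Now regard the matrix entries of $\chi(g)^{\pm1}$, for $\chi\in\mc X$, as functions on $\mc A$. They form a compact set of functions of size $O(e^{cL})$. They are polynomials of degree $O(L+1)$ in the entries of the images of a fixed symmetric generating set, so they span a space of dimension $(L+2)^{O(1)}$. Choose among them a basis of this space whose determinant has maximal modulus. By Cramer's rule,  each of our functions is a combination of the basis functions with coefficients of modulus at most $1$. We apply the first part to each basis function and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Location of the zeros}\label{sec:zeros}

Throughout this section $\Gamma$ is a Schottky group. We prove the two halves of Theorem~\ref{thmA} in the form stated in Section~\ref{sec:local}.

\subsection{The zero-free half-plane}\label{sec:upper}
Put $\sigma_1\coloneqq\delta/2+c+C_2\kappa$ with a large absolute constant $C_2$. All zeros satisfy $\Rea s\leq\sigma_0-1$. Let $T$ be a large power of $2$, and let
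\[
 \mc R_T\coloneqq\{s\mid\sigma_1\leq\Rea s\leq\sigma_0-1,\ T\leq|\Ima s|\leq2T\}.
\]
Suppose that $s=\sigma+it\in\mc R_T$ is a zero of $Z_{\Gamma_u,\chi}$. Let $f$ be as in \eqref{eq:eigen} for $\Gamma_u$, with $\|f\|_\infty=1$.

For $x\in\Lambda$ let $\mc A_L(x)$ be the set of reduced words $g=a_N\cdots a_1$ such that $x\notin\Lambda_{a_1^{-1}}$, $|g|\geq L$, and $|a_i\cdots a_1|<L$ for $i<N$. The pairs $(g,x)$ form a $D$-family with $||g|-L|\leq D$. Iterating \eqref{eq:eigen} gives
\begin{equation}\label{eq:iterate}
 f(x_u)=\sum_{g\in\mc A_L(x)}e^{-s\tau_{g,x}(u)}\chi(g)^{-1}f\big((gx)_u\big).
\end{equation}
The set $\mc A_L(x)$ depends only on the piece $\Lambda_a$ that contains $x$. By bounded distortion on these pieces, \eqref{eq:iterate} implies
\[
 \operatorname{Lip}(f)\leq O\big(e^{(\delta+c-\sigma-1+\kappa)L}\big)\operatorname{Lip}(f)+O_L(T).
\]
The exponent is negative. Using a fixed large $L$, we find $\operatorname{Lip}(f)\ll T$. By \eqref{eq:distortion}, the function $x\mapsto f(x_u)$ on $\Lambda$ is then H\"older continuous with exponent $3/4$ and constant $O(T)$. We can therefore write it as $\sum_{j\geq0}f_j$, where $\|f_j\|_\infty\ll T2^{-3j/4}$ and $f_j$ is constant on each of the $2^j$ dyadic arcs of generation $j$.

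Now take $L\coloneqq(\log T)/(7\kappa)$. From \eqref{eq:iterate} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{eq:fbound}
 \|f(x_u)\|\ll T\,P(u,x,s),
\end{equation}
where
\[
 P(u,x,s)\coloneqq\sup_{\chi\in\mc X}\sum_{j\geq0}2^{-j/4}\bigg(\sum_J\Big\|\sum_{g\in\mc A_L(x),\ gx\in J}e^{-s\tau_{g,x}(u)}\chi(g)^{-1}\Big\|^2\bigg)^{1/2}
\]
and $J$ runs through the dyadic arcs of generation $j$. This quantity does not involve $f$.

If $C_2$ is large enough, then Proposition~\ref{prop:mean} gives $\int_EP(u,x,s)\,du\ll T^{-10}$, uniformly for $x\in\Lambda$ and for $s$ in the $\kappa$-neighborhood of $\mc R_T$. For each $\chi$, the expression under the supremum is subharmonic in $s$. Hence the maximum of $P$ on $\mc R_T$ is bounded by a constant times its integral over this neighborhood. If $\Lambda_T$ is a $T^{-2}$-net of $O(T^2)$ points in $\Lambda$, then we obtain
\[
 \int_E\ \max_{x\in\Lambda_T}\ \sup_{s\in\mc R_T}P(u,x,s)\,du\ll T^{-7}.
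\]
By the Borel--Cantelli lemma, for almost every $u\in E$ the integrand is at most $T^{-2}$ for all large $T$. Then \eqref{eq:fbound} and the H\"older bound yield $\|f\|_\infty\ll T^{-1/2}$, which is impossible for large $T$. Thus $\ess(\Gamma_u,\chi)\leq\sigma_1$ for almost all $u\in E$ and all $\chi\in\mc X$. \qed

\subsection{Existence of zeros}\label{sec:lower}
Let $\chi=\mathbf 1$, and let $L$ be a large integer. Put
\[
 L_0\coloneqq(1-\kappa)L,\qquad\rho\coloneqq e^{-2\kappa L},\qquad T\coloneqq e^{C_3\kappa L},
\]
with a large absolute constant $C_3$. Let $\mc A$ be the $D$-family of those conjugacy classes whose representatives satisfy $|\gamma|\leq L$. We write $\ell_\gamma(u)\coloneqq\ell(\gamma_u)$ and
\[
 P(u,t)\coloneqq\sum_{\gamma\in\mc A}a_\gamma(u)e^{-it\ell_\gamma(u)},\qquad a_\gamma(u)\coloneqq\lambda(\gamma_u)e^{-(\ell_\gamma(u)-L_0)^2}.
\]
Then $0<a_\gamma\ll L$, and $\sum a_\gamma^2\gg_ue^{(\delta-2\kappa)L}$. Let $w(t)\coloneqq T^{-1}(1-|t|/T)$ for $T^{5/6}\leq|t|\leq T$, and $w(t)\coloneqq0$ otherwise. Comparison with the Fej\'er kernel shows that $\hat w\geq-2T^{-1/6}$ and $\hat w(0)\geq1/2$. We claim that for almost every $u\in E$ and all large $L$,
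\begin{equation}\label{eq:large}
 \int w(t)|P(u,t)|^2dt=\sum_{\gamma,\gamma'}a_\gamma a_{\gamma'}\,\hat w(\ell_\gamma-\ell_{\gamma'})\geq e^{(\delta-3\kappa)L}.
\end{equation}

Cover $E$ with bounded overlap by cubes of radius $T^{-2/3}$ with centers $u_1\in E$. On such a cube call a pair $(\gamma,\gamma')$ \emph{near} if $y\coloneqq\nabla\ell_\gamma(u_1)-\nabla\ell_{\gamma'}(u_1)$ has norm less than $\rho$, and \emph{far} otherwise. By \eqref{eq:EA}, the near pairs contribute at least
\begin{equation}\label{eq:near}
 \tfrac12\sum_\gamma a_\gamma^2-O\big(T^{-1/6}e^{(\delta+C\kappa)L}\big)\geq2e^{(\delta-3\kappa)L}
\end{equation}
to \eqref{eq:large}, provided that $L$ is large in terms of $u$.

To the contribution of the far pairs we apply Lemma~\ref{lem:cube}, with $\omega=(\gamma,\gamma',t)$. Its mean square over the cube is
\begin{equation}\label{eq:far}
 \ll L^4\sum_{y,y'}\ \iint_{|ty-t'y'|\leq T^{2/3}}w(t)w(t')\,dt\,dt',
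\end{equation}
where the sum is over two far pairs, with gradient differences $y$ and $y'$. We have $\rho\leq|y|,|y'|\ll L$. Each double integral is $O(T^{-1/3}/\rho)$. It vanishes unless, possibly after interchanging $y$ and $y'$, we have $|y-\theta y'|\leq T^{-1/6}$ for some $\theta\in[-1,1]$. Rounding $\theta$ to a multiple of $\rho^3$, we get $|y-\theta y'|<r_1$ with $r_1\asymp L\rho^3$. This forces $|\theta|\gg\rho/L$, so that $r_1/|\theta|\leq\rho$.

Let $S(\xi)\coloneqq\sum_\gamma e^{i\xi\cdot\nabla\ell_\gamma(u_1)}$. For each of the $O(\rho^{-3})$ values of $\theta$, the number of quadruples with $|y-\theta y'|<r_1$ is
\[
 \ll\Ex_{2r_1}|S(\xi)|^2|S(\theta\xi)|^2\leq\big(\Ex_{2r_1}|S|^4\ \Ex_{2r_1/|\theta|}|S|^4\big)^{1/2}\ll e^{(2\delta+C\kappa)L}
\]
by \eqref{eq:fejer} and \eqref{eq:EA}. Thus \eqref{eq:far} is $O(T^{-1/3}e^{(2\delta+C\kappa)L})$, which is $O(e^{(2\delta-7\kappa)L})$ for large $C_3$. By Chebyshev's inequality, the far pairs contribute at most $e^{(\delta-3\kappa)L}$ in modulus, outside a set of $u$ of total measure $O(e^{-\kappa L})$. Together with \eqref{eq:near} and the Borel--Cantelli lemma, this proves \eqref{eq:large}.

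Hence there is $t$ with $T^{5/6}\leq|t|\leq T$ and $|P(u,t)|\geq e^{(\delta/2-2\kappa)L}$. On the other hand, by \eqref{eq:distortion} and the Gaussian decay, adding the classes outside $\mc A$ changes $P$ by $O(e^{-L})$. Writing $Z=Z_{\Gamma_u,\mathbf 1}$, we deduce from \eqref{eq:logder} that
\[
 P(u,t)=\frac1{2i\sqrt\pi}\int_{\Rea z=2}\frac{Z'}Z(z+it)\,e^{zL_0+z^2/4}\,dz+O(e^{-L}).
\]
Suppose that $\ess(\Gamma_u,\mathbf 1)<\sigma$, where $|\sigma|\leq1$. We move the contour to $\Rea z=\sigma$, passing to the left of any zeros on this line. The finitely many residues are $O(e^{2L-t^2/8})$, and \eqref{eq:BC} gives
\[
 P(u,t)\ll T^3e^{(\sigma+\kappa)L}+e^{-L}.
\]
As $L\to\infty$, this implies $\sigma\geq\delta/2-(3C_3+3)\kappa$. The proof of Theorem~\ref{thmA} is complete. \qed

\section{The prime geodesic theorem}\label{sec:pgt}

In this section $\Gamma$ is any convex cocompact group, $c=0$, and $\chi\in\mc X$ is unitary. We write $Z=Z_{\Gamma_u,\chi}$. For almost every $u\in E$, the function $Z$ has finitely many zeros in $\Rea s>\sigma_1=\delta/2+C_2\kappa$. For Schottky groups this was shown in Section~\ref{sec:upper}, and for cocompact groups it is Selberg's theorem. Put $\sigma_2\coloneqq\sigma_1+100\kappa$.

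\subsection{A Lindel\"of bound on average}

\begin{prop}\label{prop:lindelof}
For almost every $u\in E$, all unitary $\chi\in\mc X$ and all large $T$,
\[
 \int_{T\leq|t|\leq2T}\Big|\frac{Z'}Z(\sigma_2+it)\Big|\,dt\ll_{u,\chi}T(\log T)^2.
\]
\end{prop}

\begin{proof}
We may assume that $T$ is a power of $2$. Let $Y\coloneqq T^{1/(20\kappa)}$ and $s=\sigma_2+it$ with $T\leq|t|\leq2T$. If $\Gamma_{\rm E}$ denotes Euler's Gamma function, then
\[
 \sum_{[\gamma]\neq[1]}\lambda(\gamma_u)\tr\chi(\gamma)e^{-s\ell(\gamma_u)}\exp\big(-e^{\ell(\gamma_u)}/Y\big)=\frac1{2\pi i}\int_{\Rea z=2}\frac{Z'}Z(s+z)\Gamma_{\rm E}(z)Y^z\,dz.
\]
Move the contour to $\Rea z=-99\kappa$, avoiding the zeros of $Z(s+z)$. The pole at $z=0$ gives $(Z'/Z)(s)$. The finitely many zeros contribute $O(Y^2e^{-T})$, and by \eqref{eq:BC} the new integral is $O(T^3Y^{-99\kappa})=O(1)$. On the left hand side, the classes with $|\gamma|>(\log T)/(8\kappa)=\frac52\log Y$ contribute $O(1)$.

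Let $P_\chi(u,t)$ be the sum over the remaining classes. Split it according to $L=\lfloor|\gamma|\rfloor$, and apply Proposition~\ref{prop:mean} with $\theta_\gamma=1/m(\gamma)$ and
\[
 F(z)=\frac z{1-e^{-z}}\exp(-e^z/Y).
\]
This function satisfies the required bound uniformly in $Y$. The resulting series over $L$ converges, and so $\int_E\sup_\chi|P_\chi(u,t)|\,du\ll1$. We integrate over $t$ and conclude with Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Fix $u$ for which Proposition~\ref{prop:lindelof} holds for $\chi$ and for $\mathbf 1$. Let
\[
 \psi_\chi(x)\coloneqq\sum_{[\gamma]\neq[1],\ \ell(\gamma_u)\leq\log x}\lambda(\gamma_u)\tr\chi(\gamma).
\]
Choose a smooth probability density $\varphi$ supported in $[0,1]$, and put $\tilde\varphi(z)\coloneqq\int\varphi(y)e^{zy}dy$. For $h\asymp1/x$ we have
\[
 \psi_{\chi,h}(x)\coloneqq\int\varphi(y)\psi_\chi(xe^{hy})\,dy=\frac1{2\pi i}\int_{\Rea s=2}\frac{Z'}Z(s)\frac{x^s}s\tilde\varphi(hs)\,ds.
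\]
The function $\tilde\varphi$ decays rapidly in vertical strips, and $\tilde\varphi(hs_j)=1+O(h)$ at each zero $s_j$. We move the contour to $\Rea s=\sigma_2$, passing to the left of any zeros on this line. Proposition~\ref{prop:lindelof} yields
\begin{equation}\label{eq:smooth}
 \psi_{\chi,h}(x)=\sum_{\Rea s_j>\sigma_2}\frac{x^{s_j}}{s_j}+O(x^{\sigma_2+\kappa}).
\end{equation}
Since $|\tr\chi|\leq n$ and $\psi_{\mathbf 1}$ is increasing,
\[
 |\psi_\chi(x)-\psi_{\chi,h}(x)|\leq n\big(\psi_{\mathbf 1,h}(xe^h)-\psi_{\mathbf 1,h}(xe^{-h})\big)\ll x^{\sigma_2+\kappa}.
\]
Hence \eqref{eq:smooth} also holds for $\psi_\chi$. Omitting the non-primitive classes and the factors $(1-e^{-\ell})^{-1}$ changes $\psi_\chi$ by $O(x^{\delta_u/2+\kappa})$. Partial summation completes the proof. \qed

\subsection{Proof of Corollary~\ref{corC}}
Let $R\coloneqq\frac15\log g$. Each of the following properties holds with Weil--Petersson probability tending to $1$.
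\begin{itemize}
\item The systole is at least $1/\log g$ \cite{Mirzakhani}.
\item For every $z\in\h$, the elements $\gamma$ with $d_\h(z,\gamma z)\leq R$ lie in a cyclic group. This is a consequence of the tangle-free property of Monk and Thomas \cite{MT}.
\item The first positive Laplace eigenvalue is at least $1/4-O(g^{-a})$ for an absolute constant $a>0$. This was shown by Hide, Macera and Thomas \cite{HMT}, sharpening the theorem of Anantharaman and Monk \cite{AM}.
\end{itemize}
The first two properties give $n_\Gamma(R)\leq1+2R\log g$, and hence $\kappa(\Gamma)\leq C\log\log g/\log g$. By the third, all zeros of $Z_{\Gamma,\mathbf 1}$ other than the simple zero at $1$ have real part at most $1/2+O(g^{-a/2})$. The Weil--Petersson measure belongs to the Lebesgue class, so the corollary follows from Theorem~\ref{thmB}. \qed

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, preprint (2025).

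\bibitem{Borthwick} D. Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

\bibitem{BD1} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017).

\bibitem{BD2} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{CMN} I. Calder\'on, M. Magee and F. Naud, \emph{Spectral gap for random Schottky surfaces}, preprint (2024).

\bibitem{DP} M. Doll and A. Pohl, \emph{The divisor of the twisted Selberg zeta function}, arXiv:2607.14981.

\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016).

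\bibitem{FP} K. Fedosova and A. Pohl, \emph{Meromorphic continuation of Selberg zeta functions with twists having non-expanding cusp monodromy}, Selecta Math. \textbf{26} (2020); arXiv:1709.00760.

\bibitem{Hejhal} D. Hejhal, \emph{The Selberg trace formula for $\PSL(2,\R)$, Vol. I}, Lecture Notes in Math. 548, Springer, 1976.

\bibitem{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil--Petersson random surfaces}, preprint (2025).

\bibitem{Huber} H. Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen II}, Math. Ann. \textbf{142} (1961).

\bibitem{Iwaniec} H. Iwaniec, \emph{Prime geodesic theorem}, J. Reine Angew. Math. \textbf{349} (1984).

\bibitem{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{Koyama} S. Koyama, \emph{Prime geodesic theorem for arithmetic compact surfaces}, Int. Math. Res. Not. (1998).

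\bibitem{Kra} I. Kra, \emph{Automorphic forms and Kleinian groups}, Benjamin, 1972.

\bibitem{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $\PSL_2(\mathbb Z)\backslash H^2$}, Publ. Math. IH\'ES \textbf{81} (1995).

\bibitem{MN} M. Magee and F. Naud, \emph{Explicit spectral gaps for random covers of Riemann surfaces}, Publ. Math. IH\'ES \textbf{132} (2020).

\bibitem{Mirzakhani} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013).

\bibitem{MT} L. Monk and J. Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022).

\bibitem{Naud} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005).

\bibitem{PP} S. Patterson and P. Perry, \emph{The divisor of Selberg's zeta function for Kleinian groups}, Duke Math. J. \textbf{106} (2001).

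\bibitem{PS} A. Pohl and L. Soares, \emph{Density of resonances for covers of Schottky surfaces}, J. Spectr. Theory \textbf{10} (2020).

\bibitem{Selberg} A. Selberg, \emph{Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian Math. Soc. \textbf{20} (1956).

\bibitem{SY} K. Soundararajan and M. Young, \emph{The prime geodesic theorem}, J. Reine Angew. Math. \textbf{676} (2013).

\bibitem{Sullivan1} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979).

\bibitem{Sullivan2} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II}, Acta Math. \textbf{155} (1985).

\bibitem{Weil} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964).

\end{thebibliography}

\end{document}
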